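\documentclass{amsart}

\usepackage{lmodern}
\usepackage{microtype}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{problem}{Problem}

\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The sharp reproducing kernel thesis for Hankel operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hankel operator $\mathbf{H}_\varphi$ on the Hardy space $H^2$ is bounded as soon as it is bounded on the normalized reproducing kernels $k_z$. We solve the extremal problem behind this theorem by showing that $\|\mathbf{H}_\varphi\|\leq\sqrt{1+e^2}\,\sup_z\|\mathbf{H}_\varphi k_z\|_2$ and that $\sqrt{1+e^2}$ is the best constant. Equality holds for some nonzero Hankel operators, but for none that attains its norm. The same number is the exact constant in Fefferman's duality theorem with the Garsia norm, both in the disc and in the unit ball of every dimension, and in the discrete Weiss conjecture for Hilbert space contractions. We also answer a question of Brevig and Seip on apical Helson--Szeg\H{o} weights.
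\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the relation between the norm of a Hankel operator and its action on reproducing kernels. The two are comparable, which is the operator theoretic form of Fefferman's duality theorem, and our aim is to find out exactly how far apart they can be. Let $\mathbb{D}$ be the unit disc and $\mathbb{T}$ the unit circle, the latter with normalized arc length measure. We write $H^p$ for the Hardy spaces, and $P$ and $\overline{P}$ for the orthogonal projections of $L^2$ onto $H^2$ and onto its complex conjugate $\overline{H^2}$. The Hankel operator with \emph{symbol} $\varphi$ in $H^2$ is given on bounded functions $f$ in $H^2$ by
\[\mathbf{H}_\varphi f \coloneqq \overline{P}(\overline{\varphi} f).\]
Unless we say otherwise, symbols are scalar-valued. If $\varphi$ takes values in $\ell^2$, then $f$ remains scalar-valued and the definition is read coordinatewise.

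Our starting point is the work of Brevig \cite{Brevig22} and of Brevig and Seip \cite{BS24} on the cases of equality in the elementary estimates
\begin{equation}\label{eq:basic}
	\|\varphi\|_2 \leq \|\mathbf{H}_\varphi\| \leq \|\varphi\|_\infty.
\end{equation}
Neither of these estimates can be reversed, even up to a constant. The lower one comes from testing $\mathbf{H}_\varphi$ on the reproducing kernel at the origin, and the situation changes if we test on all the normalized kernels
\[k_z(\zeta) \coloneqq \frac{\sqrt{1-|z|^2}}{1-\overline{z}\zeta}, \qquad z \in \mathbb{D}.\]
We set
\[K(\varphi) \coloneqq \sup_{z\in\mathbb{D}} \|\mathbf{H}_\varphi k_z\|_2,\]
so that $\|\varphi\|_2\leq K(\varphi)\leq\|\mathbf{H}_\varphi\|$. Bonsall \cite{Bonsall84} deduced from the theorems of Nehari and Fefferman that $\|\mathbf{H}_\varphi\|\leq C K(\varphi)$ for an absolute constant $C$. This is known as the \emph{reproducing kernel thesis} for Hankel operators. Jacob, Partington, and Pott \cite{JPP10}, building on work of Petermichl, Treil, and Wick \cite{PTW07}, obtained $C=4\sqrt{2e}$. To our knowledge, the strongest result to date is due to Treil.

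\begin{theorem}[{\cite[Thm.~1.1]{Treil15}}]\label{thm:treil}
	If $\varphi$ is a scalar-valued or $\ell^2$-valued symbol, then $\|\mathbf{H}_\varphi\|\leq 2\sqrt{e}\,K(\varphi)$.
\end{theorem}

Dyakonov \cite{Dyakonov26} has recently discussed the symbols for which $\|\mathbf{H}_\varphi\|/K(\varphi)$ takes its least possible value $1$. We are not aware that a value has been proposed for the supremum of this ratio. Our main result determines it.

\begin{theorem}\label{thm:main}
	If $\varphi$ is a scalar-valued or $\ell^2$-valued symbol, then
	\begin{equation}\label{eq:main}
		\|\mathbf{H}_\varphi\| \leq \sqrt{1+e^2}\,K(\varphi).
	\end{equation}
	The constant $\sqrt{1+e^2}=2.896\ldots$ is best possible, already for scalar-valued polynomial symbols.
\end{theorem}

Recall that $\mathbf{H}_\varphi$ is \emph{norm-attaining} if $\|\mathbf{H}_\varphi f\|_2=\|\mathbf{H}_\varphi\|$ for some unit vector $f$. By \cite[Thm.~2]{BS24}, a norm-attaining operator gives equality in the upper estimate of \eqref{eq:basic} only if $\varphi$ is a multiple of an inner function. The estimate \eqref{eq:main} is more rigid still, although it does have extremals.

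\begin{theorem}\label{thm:equality}
	There is a symbol $\varphi\neq0$ with $K(\varphi)<\infty$ for which equality holds in \eqref{eq:main}. If $\varphi$ is any such symbol, then $\mathbf{H}_\varphi$ is not norm-attaining. In particular, it is not compact.
\end{theorem}

By following the line segment from the constant symbol $1$ to an extremal symbol, we see that the range of $\|\mathbf{H}_\varphi\|/K(\varphi)$ is precisely the interval $[1,\sqrt{1+e^2}\,]$.

Both theorems rest on a sharp form of Fefferman's inequality \cite{FS72}. Its proof does not depend on the dimension, so we state it in the unit ball $\mathbb{B}_d$ of $\mathbb{C}^d$, where the duality theorem is due to Coifman, Rochberg, and Weiss \cite{CRW76}. Norms and inner products are taken with respect to normalized surface measure $\sigma$ on the sphere. For a square integrable function $f$ on the sphere, we set
\[\mathcal{P}f(z) \coloneqq \int \frac{(1-|z|^2)^d}{|1-\langle z,\zeta\rangle|^{2d}}\,f(\zeta)\,d\sigma(\zeta) \qquad\text{and}\qquad V_f \coloneqq \mathcal{P}(|f|^2)-|\mathcal{P}f|^2.\]
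If $d=1$, then $\mathcal{P}f$ is the usual Poisson integral. The \emph{Garsia norm}
\[\|f\|_G \coloneqq \sup_{z\in\mathbb{B}_d} \sqrt{V_f(z)}\]
is the conformally invariant quadratic norm on BMO (see e.g.~\cite[Ch.~VI]{Garnett07}). Its relevance here is Bonsall's observation that $K(\varphi)=\|\psi\|_G$ for $\psi(\zeta)=\zeta\varphi(\zeta)$.

\begin{theorem}\label{thm:fefferman}
	Fix $d\geq1$. Let $F$ and $\psi$ be scalar-valued or $\ell^2$-valued functions in $H^2(\mathbb{B}_d)$ with $\psi(0)=0$ and $\|\psi\|_G\leq1$. Then
	\begin{equation}\label{eq:fefferman}
		|\langle F,\psi\rangle| + \frac{2e}{\sqrt{1+e^2}}\,|F(0)| \leq \sqrt{1+e^2}\,\|F\|_1.
	\end{equation}
	Both constants are sharp for every $d$, in the following sense. If $A>0$ and $B$ are real numbers such that $|\langle F,\psi\rangle|+B|F(0)|\leq A\|F\|_1$ for all scalar-valued $F$ and $\psi$ as above, then $A\geq\sqrt{1+e^2}$. If in addition $A=\sqrt{1+e^2}$, then $B\leq 2e/\sqrt{1+e^2}$.
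\end{theorem}

The term $|F(0)|$ in \eqref{eq:fefferman} is what rules out norm-attaining extremals in Theorem~\ref{thm:equality}. Bellman function proofs of $H^1$--BMO duality have been given by Slavin and Volberg \cite{SV08} and by Os\k{e}kowski \cite{Osekowski21}, and the latter paper finds the best constant in a real-variable version on an interval. Those results use real-variable norms on $H^1$ and BMO. Exact information on Hankel operators requires the $L^1$ norm of an analytic function, as in \eqref{eq:fefferman}.

Several classical theorems are closely tied to the reproducing kernel thesis, and we obtain their sharp forms as well. Below, $\omega_z$ is harmonic measure at $z$, $\tilde{v}$ is the conjugate function of $v$, and $\|\cdot\|_{\mathrm{ess}}$ is the essential norm.

\begin{corollary}\label{cor:forms}
	The following statements hold, and each constant is best possible.
	\begin{enumerate}
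		\item[(i)] If $f$ is in $L^\infty$, then
		\[\dist_{L^\infty}(f,H^\infty) \leq \sqrt{1+e^2}\,\sup_{z\in\mathbb{D}} \dist_{L^2(\omega_z)}(f,H^\infty).\]
		\item[(ii)] Every real function $f$ in $\mathrm{BMO}(\mathbb{T})$ can be written as $f=c+u+\tilde{v}$, where $c$ is a constant and $u$ and $v$ are real functions with
		\[\|u^2+v^2\|_\infty \leq \frac{1+e^2}{2}\,\|f\|_G^2.\]
		\item[(iii)] If $\mathbf{H}_\varphi$ is bounded, then
		\[\|\mathbf{H}_\varphi\|_{\mathrm{ess}}\leq\sqrt{1+e^2}\,\limsup_{|z|\to1^-}\|\mathbf{H}_\varphi k_z\|_2.\]
		\item[(iv)] If $T$ is a contraction on a Hilbert space and $x$ and $y$ are vectors, then
		\[\sum_{n=0}^\infty |\langle T^n x,y\rangle|^2 \leq (1+e^2)\,\|y\|^2 \sup_{z\in\mathbb{D}}\,(1-|z|^2)\,\|(I-zT)^{-1}x\|^2.\]
	\end{enumerate}
\end{corollary}

Part (ii) is the Fefferman--Stein decomposition. Part (iv), without the value of the constant, is the discrete form \cite{Harper06} of the Weiss conjecture for contraction semigroups, which was proved by Jacob and Partington \cite{JP01}. The reduction of this problem to vector-valued Hankel operators is known.

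We prove \eqref{eq:fefferman} by exhibiting a subharmonic function, in the tradition of Burkholder's method and the Bellman function method. The use of $V_\psi$ as a variable goes back to Uchiyama's lemma and to \cite{PTW07,Treil15}, and related subharmonicity conditions occur in the work of Berndtsson and Ransford \cite{BR86} on the corona theorem. What is new is the function itself, which is an envelope of elementary subharmonic functions. For the lower bounds, we insert a given pair $(F,\psi)$ at a high frequency into an outer function whose modulus takes two values. The substitution $\zeta\mapsto\zeta^N$ is a standard way of imitating a martingale on the circle (see e.g.~\cite{Bourgain83}). The point here is to do so without any loss in the Garsia norm.

All proofs are given in Section~\ref{sec:proofs}. In Section~\ref{sec:remarks} we pose two problems and answer Problem~2 of \cite{BS24}.

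\section{Proofs}\label{sec:proofs}

Throughout this section we write
\[\gamma \coloneqq 1+e^{-2} \qquad\text{and}\qquad C_* \coloneqq \sqrt{1+e^2} = e\sqrt{\gamma}.\]

We begin with \eqref{eq:fefferman}, for which we need the invariant Laplacian
\[\widetilde{\Delta} \coloneqq 4(1-|z|^2)\sum_{j,k=1}^d (\delta_{jk}-z_j\overline{z}_k)\,\partial_j\overline{\partial}_k.\]
When $d=1$, this is a positive function times the ordinary Laplacian. Recall from \cite[Ch.~3--4]{Rudin80} that $\mathcal{P}$ reproduces $H^2(\mathbb{B}_d)$, that $\widetilde{\Delta}\mathcal{P}f=0$ for every integrable $f$, and that $\widetilde{\Delta}$ commutes with unitary maps. Since the coefficient matrix is positive definite, $\widetilde{\Delta}U\geq0$ holds everywhere if $U$ is smooth and plurisubharmonic, and it holds at any local minimum of a smooth function $U$. Moreover, if $U$ is smooth and $\widetilde{\Delta}U\geq0$ in $\mathbb{B}_d$, then
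\begin{equation}\label{eq:submean}
	U(0) \leq \int U(r\zeta)\,d\sigma(\zeta), \qquad 0<r<1.
\end{equation}
This follows from the maximum principle applied to the average of $U$ over the unitary group.

\begin{proof}[Proof of the estimate \eqref{eq:fefferman}]
	We will show that if $\psi(0)=0$ and $\|\psi\|_G^2<\gamma$, then
	\begin{equation}\label{eq:scaled}
		\re\langle F,\psi\rangle + 2|F(0)| \leq (e+e^{-1})\|F\|_1.
	\end{equation}
	We then get \eqref{eq:fefferman} by applying \eqref{eq:scaled} to $t\sqrt{\gamma}\,\psi$ for every complex $t$ with $|t|<1$ and dividing by $\sqrt{\gamma}$. In proving \eqref{eq:scaled}, we may assume that $F$ has no zeros in $\mathbb{B}_d$. Indeed, we can append the coordinate $\varepsilon>0$ to $F$ and the coordinate $0$ to $\psi$, and let $\varepsilon\to0^+$ at the end.

	For $R>0$, consider the function
	\[U_R \coloneqq \frac{|F-R\psi|^2}{2R} + R\log\frac{|F|}{R} + \frac{R}{2}\Big(3+\gamma-\mathcal{P}(|\psi|^2)\Big)\]
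	in $\mathbb{B}_d$. The first two terms are smooth and plurisubharmonic, and the third is annihilated by $\widetilde{\Delta}$. Hence $\widetilde{\Delta}U_R\geq0$. Write $F\cdot\overline{\psi}$ for the pointwise inner product. Expanding the square, we find that
	\begin{equation}\label{eq:UR}
		U_R = |F|\,Q\Big(\frac{|F|}{R},V_\psi\Big) - \re (F\cdot\overline{\psi}),
	\end{equation}
	where
	\[Q(s,u) \coloneqq \frac{s}{2}+\frac{2\log s+3+\gamma-u}{2s}.\]

	We next maximize $Q(s,u)$ over $0<s\leq1$ for a fixed $u$ with $0\leq u<\gamma$. We have
	\[\frac{\partial Q}{\partial s}(s,u) = \frac{\rho(s)-(\gamma-u)}{2s^2}, \qquad\text{where}\qquad \rho(s)\coloneqq s^2-1-2\log s.\]
	The function $\rho$ decreases from $\infty$ to $0$ on $(0,1]$, its derivative is negative on $(0,1)$, and $\rho(e^{-1})=\gamma$. The maximum is therefore attained at the solution $s(u)$ of $\rho(s)=\gamma-u$. This solution depends smoothly on $u$ and satisfies $e^{-1}\leq s(u)<1$. Inserting the equation for $s(u)$ into $Q$, we get
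	\begin{equation}\label{eq:h}
		h(u) \coloneqq \max_{0<s\leq1} Q(s,u) = s(u)+\frac{1}{s(u)}, \qquad\text{so that}\qquad 2\leq h(u)\leq e+e^{-1}.
	\end{equation}

	Since $0\leq V_\psi<\gamma$, we can define a smooth function in $\mathbb{B}_d$ by
	\[U \coloneqq |F|\,h(V_\psi) - \re (F\cdot\overline{\psi}).\]
	We claim that $\widetilde{\Delta}U\geq0$. Fix a point $z_0$ and choose $R\coloneqq |F(z_0)|/s(V_\psi(z_0))$. Then $|F|/R<1$ at $z_0$, and hence also in a neighborhood of $z_0$. By \eqref{eq:UR} and \eqref{eq:h}, we have $U\geq U_R$ in this neighborhood, with equality at $z_0$. Thus $U-U_R$ has a local minimum at $z_0$, and $\widetilde{\Delta}U(z_0)\geq\widetilde{\Delta}U_R(z_0)\geq0$ as claimed.

	Let $F_r(\zeta)\coloneqq F(r\zeta)$ and $\psi_r(\zeta)\coloneqq\psi(r\zeta)$. Using that $\psi(0)=0$ along with \eqref{eq:submean} and the two bounds in \eqref{eq:h}, we obtain
	\[2|F(0)| \leq U(0) \leq \int U(r\zeta)\,d\sigma(\zeta) \leq (e+e^{-1})\|F_r\|_1-\re\langle F_r,\psi_r\rangle.\]
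	Since $F_r\to F$ and $\psi_r\to\psi$ in $L^2$ as $r\to1^-$, this gives \eqref{eq:scaled}.
\end{proof}

The lower bounds require three lemmas, all set in the unit disc. For a function $f$ on $\mathbb{T}$ and a positive integer $N$, we write $f^{[N]}(\zeta)\coloneqq f(\zeta^N)$. If $a$, $b$, $f$, and $g$ are trigonometric polynomials, then
\begin{equation}\label{eq:indep}
	\big\langle a f^{[N]}, b g^{[N]}\big\rangle = \langle a,b\rangle\langle f,g\rangle \qquad\text{and}\qquad \big\|a f^{[N]}\big\|_1 = \|a\|_1\|f\|_1+o(1)
\end{equation}
for large $N$. The first identity is seen by comparing Fourier coefficients. The second follows from the first on approximating $|a|$ and $|f|$ uniformly by trigonometric polynomials. Our first lemma is the corresponding statement for the function $V$.

\begin{lemma}\label{lem:glue}
	Let $g$ and $b$ be trigonometric polynomials, and let $\psi$ be an analytic polynomial with $\psi(0)=0$. As $N\to\infty$, we have
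	\[V_{g+b\psi^{[N]}}(z) = V_g(z)+\mathcal{P}(|b|^2)(z)\,V_\psi(z^N)+o(1)\]
	uniformly for $z$ in $\mathbb{D}$.
\end{lemma}
\begin{proof}
	We first show that if $a$ and $f$ are trigonometric polynomials, then
	\begin{equation}\label{eq:product}
		\mathcal{P}\big(af^{[N]}\big)(z) = \mathcal{P}a(z)\,\mathcal{P}f(z^N)+o(1)
	\end{equation}
	uniformly in $\mathbb{D}$. It is enough to consider $a=\zeta^j$ and $f=\zeta^k$ with $k\neq0$. If $r=|z|$ and $N>|j|$, then the error in \eqref{eq:product} has modulus
	\[r^{|j+kN|}-r^{|j|+|k|N} \leq r^{N-|j|}\big(1-r^{2|j|}\big),\]
	which tends to $0$ uniformly for $0\leq r<1$.

	We now expand $|g+b\psi^{[N]}|^2$ and apply \eqref{eq:product} to each term, and we apply it also to $g+b\psi^{[N]}$ itself. With $w=z^N$, and with $V_b$ and all Poisson integrals evaluated at $z$, the outcome is
	\begin{multline*}
		V_{g+b\psi^{[N]}}(z) = V_g(z)+\mathcal{P}(|b|^2)\,V_\psi(w) \\
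		+2\re\Big(\psi(w)\big(\mathcal{P}(b\overline{g})-\mathcal{P}b\,\overline{\mathcal{P}g}\big)\Big)+|\psi(w)|^2\,V_b+o(1).
	\end{multline*}
	The functions $\mathcal{P}(b\overline{g})-\mathcal{P}b\,\overline{\mathcal{P}g}$ and $V_b$ are continuous in the closed disc and vanish on $\mathbb{T}$. The functions $\psi(z^N)$ are uniformly bounded and tend to $0$ uniformly on compact subsets of $\mathbb{D}$. The terms on the second line therefore tend to $0$ uniformly.
\end{proof}

Let $\mathscr{A}$ be the set of pairs $(F,\psi)$ of scalar-valued analytic polynomials with $F(0)=1$, $\psi(0)=0$, and $\|\psi\|_G\leq1$. For $A>0$, we define
\[D(A) \coloneqq \inf_{(F,\psi)\in\mathscr{A}}\big(A\|F\|_1-\re\langle F,\psi\rangle\big).\]
The pair $(1,0)$ shows that $D(A)\leq A$. The next lemma bounds $D(A)$ in terms of itself.

\begin{lemma}\label{lem:recursion}
	Suppose that $D(A)>-\infty$. Let $g$ be a function in $H^\infty$ with $g(0)=1$, let $E$ be a measurable subset of $\mathbb{T}$, and let $c>0$ be a number such that
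	\begin{equation}\label{eq:budget}
		c^2\,V_g(z)+\omega_z(E)\leq1
	\end{equation}
	for every $z$ in $\mathbb{D}$. Then
	\[\Big(1-\int_E|g|\Big)D(A) \leq A\int_{\mathbb{T}\setminus E}|g| - c\big(\|g\|_2^2-1\big).\]
\end{lemma}
\begin{proof}
	Set $a\coloneqq\chi_E\,g$ and $b\coloneqq\chi_E\,g/|g|$, and let $g_n$, $a_n$, and $b_n$ be the $n$th Fej\'er means of $g$, $a$, and $b$. Then $g_n$ is an analytic polynomial with $g_n(0)=1$. The assumption \eqref{eq:budget} says that $c^2V_g+\mathcal{P}(|b|^2)\leq1$ in $\mathbb{D}$. At each point, the left-hand side is a nonnegative quadratic form in the pair $(g,b)$, and so it is convex. The condition is also preserved when $g$ and $b$ are rotated by the same angle. Since Fej\'er means are averages of rotations, it follows that
	\begin{equation}\label{eq:budgetn}
		c^2V_{g_n}+\mathcal{P}(|b_n|^2)\leq1 \qquad\text{in } \mathbb{D}.
	\end{equation}

	Fix a pair $(F,\psi)$ in $\mathscr{A}$. For $N>2n$, the functions
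	\[F_N \coloneqq g_n+a_n\,(F-1)^{[N]} \qquad\text{and}\qquad \psi_N\coloneqq c\,(g_n-1)+b_n\,\psi^{[N]}\]
	are analytic polynomials with $F_N(0)=1$ and $\psi_N(0)=0$. Lemma~\ref{lem:glue} and \eqref{eq:budgetn} show that $\limsup_{N\to\infty}\|\psi_N\|_G\leq1$. Hence, if $0<t<1$, then $(F_N,t\psi_N)$ is in $\mathscr{A}$ for all large $N$, so that
	\[D(A)\leq A\|F_N\|_1-t\re\langle F_N,\psi_N\rangle.\]
	In each of $F_N$ and $\psi_N$, the first term has frequencies at most $n$ and the second has frequencies greater than $n$. Using also that $F_N=(g_n-a_n)+a_nF^{[N]}$, we get from \eqref{eq:indep} that
	\begin{align*}
		\langle F_N,\psi_N\rangle &= c\big(\|g_n\|_2^2-1\big)+\langle a_n,b_n\rangle\langle F,\psi\rangle, \\
		\|F_N\|_1 &\leq \|g_n-a_n\|_1+\|a_n\|_1\|F\|_1+o(1)
	\end{align*}
	for large $N$. We let $N\to\infty$, then $t\to1^-$, and then $n\to\infty$. The Fej\'er means converge in $L^2$, and $\langle a,b\rangle=\|a\|_1=\int_E|g|$. We conclude that
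	\[D(A) \leq A\int_{\mathbb{T}\setminus E}|g| - c\big(\|g\|_2^2-1\big)+\big(A\|F\|_1-\re\langle F,\psi\rangle\big)\int_E|g|.\]
	It remains to take the infimum over $\mathscr{A}$ and to rearrange, which is permitted because $D(A)$ is finite.
\end{proof}

We will apply Lemma~\ref{lem:recursion} to an outer function whose modulus is slightly greater than $1$ on most of the circle and equal to a fixed smaller number on the rest.

\begin{lemma}\label{lem:lambda}
	If $D(A)>-\infty$, then
	\begin{equation}\label{eq:lambda}
		(1-\lambda)D(A) \leq Ae^{-\lambda}-\sqrt{2\lambda-1+e^{-2\lambda}}
	\end{equation}
	for every $\lambda>0$.
\end{lemma}
\begin{proof}
	For $\eta>0$, set $p\coloneqq\eta/(\eta+\lambda)$ and let $E$ be an arc of measure $1-p$. Let $g$ be the outer function with $g(0)>0$ and
	\[|g| =
	\begin{cases}
		e^{\eta}, & \text{on } E; \\
		e^{-\lambda}, & \text{on } \mathbb{T}\setminus E.
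	\end{cases}\]
	Since $(1-p)\eta=p\lambda$, we have $g(0)=1$. If $t\coloneqq1-\omega_z(E)$, then the inequality $e^{-x}\geq1-x$ gives
	\[V_g(z) = (1-t)e^{2\eta}+te^{-2\lambda}-e^{2\eta}e^{-2(\eta+\lambda)t} \leq t\big(e^{-2\lambda}+(2\eta+2\lambda-1)e^{2\eta}\big).\]
	Thus \eqref{eq:budget} holds with $c\coloneqq\big(e^{-2\lambda}+(2\eta+2\lambda-1)e^{2\eta}\big)^{-1/2}$, and Lemma~\ref{lem:recursion} yields
	\[\big(1-(1-p)e^{\eta}\big)D(A) \leq Ape^{-\lambda}-c\big((1-p)e^{2\eta}+pe^{-2\lambda}-1\big).\]
	We divide by $p$ and let $\eta\to0^+$. Since $\eta/p\to\lambda$, we have
	\[\frac{1-(1-p)e^{\eta}}{p}\to1-\lambda \qquad\text{and}\qquad \frac{(1-p)e^{2\eta}+pe^{-2\lambda}-1}{p}\to2\lambda-1+e^{-2\lambda}.\]
	The latter limit is also the limit of $c^{-2}$, and \eqref{eq:lambda} follows.
\end{proof}

\begin{proof}[Proof of the sharpness in Theorem~\ref{thm:fefferman}]
	Suppose that $A$ and $B$ are as in the statement of the theorem. We claim that $D(A)\geq B$. This is immediate if $d=1$. If $d\geq2$, then by a theorem of Aleksandrov \cite{Aleksandrov82} there is a nonconstant bounded holomorphic function $I$ in $\mathbb{B}_d$ with $|I|=1$ almost everywhere on the sphere. After composing with an automorphism of $\mathbb{D}$, we may assume that $I(0)=0$. Since $\mathcal{P}$ reproduces the powers of $I$, we have $\mathcal{P}(f\circ I)=(\mathcal{P}f)\circ I$ for every trigonometric polynomial $f$, and hence for every continuous function $f$ on $\mathbb{T}$. For $(F,\psi)$ in $\mathscr{A}$, it follows that
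	\[V_{\psi\circ I}=V_\psi\circ I\leq1, \qquad \|F\circ I\|_1=\|F\|_1, \qquad \langle F\circ I,\psi\circ I\rangle=\langle F,\psi\rangle.\]
	The assumed inequality for $F\circ I$ and $\psi\circ I$ now proves the claim.

	In particular, Lemma~\ref{lem:lambda} applies. The choice $\lambda=1$ in \eqref{eq:lambda} gives $A\geq e\sqrt{\gamma}=C_*$. If $A=C_*$, then the right-hand side of \eqref{eq:lambda} vanishes at $\lambda=1$. Dividing by $1-\lambda$ and letting $\lambda\to1^-$, we find that
	\[B\leq D(C_*)\leq\frac{C_*}{e}+\frac{1-e^{-2}}{\sqrt{\gamma}}=\frac{2}{\sqrt{\gamma}}=\frac{2e}{C_*}. \qedhere\]
\end{proof}

To pass to Hankel operators, we recall two standard facts. Given a symbol $\varphi$, we set $\psi(\zeta)\coloneqq\zeta\varphi(\zeta)$. In the decomposition
\[\overline{\varphi}k_z=\zeta\big(\overline{\psi}-\overline{\psi(z)}\big)k_z+\zeta\,\overline{\psi(z)}\,k_z,\]
the first term is in $\overline{H^2}$ and the second is orthogonal to $\overline{H^2}$. Since $|k_z|^2$ is the Poisson kernel, we obtain Bonsall's identity
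\begin{equation}\label{eq:bonsall}
	\|\mathbf{H}_\varphi k_z\|_2^2=V_\psi(z), \qquad\text{whence}\qquad K(\varphi)=\|\psi\|_G.
\end{equation}
This holds also for $\ell^2$-valued symbols. The second fact is Nehari's theorem \cite{Nehari57}, which states that for scalar-valued symbols,
\begin{equation}\label{eq:nehari}
	\|\mathbf{H}_\varphi\| = \min_{P\phi=\varphi}\|\phi\|_\infty = \sup_F|\langle F,\psi\rangle|.
\end{equation}
The supremum is over the analytic polynomials $F$ with $F(0)=0$ and $\|F\|_1\leq1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Let $f$ be a scalar-valued analytic polynomial, and let $g$ be an analytic polynomial with values in the same space as $\varphi$. By \eqref{eq:fefferman}, \eqref{eq:bonsall}, and the Cauchy--Schwarz inequality,
	\[|\langle\mathbf{H}_\varphi f,\overline{g}\rangle| = |\langle\zeta fg,\psi\rangle| \leq C_*\|\psi\|_G\|fg\|_1 \leq C_*K(\varphi)\|f\|_2\|g\|_2.\]
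	This proves \eqref{eq:main}.

	Suppose next that $\|\mathbf{H}_\varphi\|\leq AK(\varphi)$ for every scalar-valued polynomial symbol. If $(F,\psi)$ is in $\mathscr{A}$, then \eqref{eq:bonsall} and \eqref{eq:nehari} show that
	\[|\langle F,\psi\rangle| = |\langle F-1,\psi\rangle| \leq A\big(\|F\|_1+1\big).\]
	Hence $D(A)\geq-A$, and Lemma~\ref{lem:lambda} with $\lambda=1$ gives $A\geq C_*$.
\end{proof}

In the next proof, we obtain an extremal symbol by placing better and better polynomial symbols on widely separated scales. The second half of the proof uses the uniqueness argument of Adamjan, Arov, and Kre\u{\i}n \cite{AAK68}, in the form it takes in \cite{BS24}.

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
	Set $\psi_0\coloneqq0$. We will construct analytic polynomials $\psi_n$ and $F_n$ that vanish at the origin and satisfy
	\begin{equation}\label{eq:induction}
		\|\psi_n\|_G<1, \qquad \|F_n\|_1<1, \qquad |\langle F_n,\psi_n\rangle|>C_*-\frac{1}{n}
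	\end{equation}
	for $n\geq1$. We also require that all frequencies of $\psi_n-\psi_{n-1}$ exceed the degrees of the polynomials constructed before step $n$.

	Suppose that step $n-1$ has been completed. By Theorem~\ref{thm:main}, \eqref{eq:bonsall}, and \eqref{eq:nehari}, there are analytic polynomials $F$ and $\xi$ vanishing at the origin such that $\|F\|_1=1$, $\|\xi\|_G<1$, and $|\langle F,\xi\rangle|>C_*-1/n$. Let $b(\zeta)\coloneqq((1+\zeta)/2)^M$. Then $\|b\|_\infty=1$, and $\mathcal{P}(|b|^2)\to0$ uniformly on compact subsets of $\mathbb{D}$ as $M\to\infty$. The function $V_{\psi_{n-1}}$ has supremum less than $1$ and tends to $0$ at the boundary. We can therefore fix $M$ so large that
	\[\sup_{\mathbb{D}}\Big(V_{\psi_{n-1}}+\|\xi\|_G^2\,\mathcal{P}(|b|^2)\Big)<1.\]
	Since $\|b\|_\infty=1$, there is a trigonometric polynomial $a$ with $\|a\|_1<1$ and $|\langle a,b\rangle\langle F,\xi\rangle|>C_*-1/n$. By Lemma~\ref{lem:glue} and \eqref{eq:indep}, the functions
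	\[\psi_n\coloneqq\psi_{n-1}+b\,\xi^{[N]} \qquad\text{and}\qquad F_n\coloneqq aF^{[N]}\]
	have all the required properties when $N$ is large enough.

	The increments $\psi_n-\psi_{n-1}$ are orthogonal and $\|\psi_n\|_2\leq\|\psi_n\|_G<1$, so $\psi_n$ converges in $H^2$ to a function $\psi=\zeta\varphi$. We have $V_{\psi_n}\to V_\psi$ pointwise, and hence $K(\varphi)\leq1$. We also have $\langle F_n,\psi\rangle=\langle F_n,\psi_n\rangle$, so \eqref{eq:nehari} and \eqref{eq:induction} give $\|\mathbf{H}_\varphi\|\geq C_*$. Thus equality holds in \eqref{eq:main}.

	Now let $\varphi$ be any symbol with $K(\varphi)=1$ and $\|\mathbf{H}_\varphi\|=C_*$, and set $\psi\coloneqq\zeta\varphi$. Let $\alpha$ be a complex number with $|\alpha|\leq2e/C_*$. By \eqref{eq:fefferman}, we have $|\langle F,\psi+\alpha\rangle|\leq C_*\|F\|_1$ for every $F$ in $H^2$. The Hahn--Banach theorem provides a function $\beta_\alpha$ with $\|\beta_\alpha\|_\infty\leq C_*$ and $P\beta_\alpha=\psi+\alpha$. The functions $\phi_\alpha\coloneqq\overline{\zeta}\beta_\alpha$ are distinct, and they all satisfy $P\phi_\alpha=\varphi$. Hence $\mathbf{H}_\varphi f=\overline{P}(\overline{\phi_\alpha}f)$ for every $f$ in $H^2$.

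	Assume that $\|\mathbf{H}_\varphi f\|_2=C_*$ for a unit vector $f$, and set $G\coloneqq C_*^{-1}f\,\overline{\mathbf{H}_\varphi f}$. Then $G$ is in $H^1$ and $\|G\|_1\leq1$, while
	\[\langle G,\phi_\alpha\rangle = C_*^{-1}\big\langle\overline{\phi_\alpha}f,\mathbf{H}_\varphi f\big\rangle = C_* \geq \|\phi_\alpha\|_\infty.\]
	In particular, $G$ is nontrivial and thus nonzero almost everywhere. Equality in H\"older's inequality forces $\phi_\alpha=C_*G/|G|$ for every $\alpha$. This is impossible, since the functions $\phi_\alpha$ are distinct.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:forms}]
	(i) Let $\varphi\coloneqq P(\overline{\zeta f})$. Then $\|\mathbf{H}_\varphi g\|_2=\dist_{L^2}(fg,H^2)$ for $g$ in $H^2$. Since $k_zH^\infty$ is dense in $H^2$, we get $\|\mathbf{H}_\varphi k_z\|_2=\dist_{L^2(\omega_z)}(f,H^\infty)$, while \eqref{eq:nehari} gives $\|\mathbf{H}_\varphi\|=\dist_{L^\infty}(f,H^\infty)$. Every polynomial symbol arises in this way, so both the estimate and its sharpness follow from Theorem~\ref{thm:main}.

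	(ii) Write $f$ as a constant plus $\psi+\overline{\psi}$, where $\psi=\zeta\varphi$ is in $H^2$. Since the Poisson integral of $(\psi-\psi(z))^2$ vanishes at $z$, we have $V_f=2V_\psi$, and hence $\|f\|_G^2=2K(\varphi)^2$. Let $u$ and $v$ be bounded real functions. The function $\tilde{v}-iv$ is in $H^2$, so the real function $f-u-\tilde{v}$ is constant if and only if $f-u-iv$ is in $H^2$. This in turn means that $P\phi=\varphi$ for $\phi=\overline{\zeta}(u-iv)$. By \eqref{eq:nehari}, the least possible value of $\|u^2+v^2\|_\infty$ is $\|\mathbf{H}_\varphi\|^2$, and we conclude by Theorem~\ref{thm:main}.

	(iii) Let $Sy\coloneqq\overline{P}(\zeta y)$ be the backward shift on $\overline{H^2}$. Then $S^n\mathbf{H}_\varphi$ is a Hankel operator, and $\mathbf{H}_\varphi-(S^*)^nS^n\mathbf{H}_\varphi$ has finite rank. By Theorem~\ref{thm:main},
	\[\|\mathbf{H}_\varphi\|_{\mathrm{ess}} \leq \|S^n\mathbf{H}_\varphi\| \leq C_*\sup_{z\in\mathbb{D}}\|S^n\mathbf{H}_\varphi k_z\|_2.\]
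	The contractions $S^n$ tend to $0$ uniformly on the compact set $\{\mathbf{H}_\varphi k_z:|z|\leq r\}$ for each $r<1$, so the estimate follows on letting $n\to\infty$. An operator that is not norm-attaining has essential norm equal to its norm. The symbol from Theorem~\ref{thm:equality} therefore gives equality.

	(iv) By duality in $\ell^2$, the estimate holds for every $y$ if and only if
	\begin{equation}\label{eq:weiss}
		\|f(T)x\| \leq C_*\|f\|_2\sup_{z\in\mathbb{D}}\|k_z(T)x\|
	\end{equation}
	for every analytic polynomial $f$. Suppose first that $\|T\|<1$ and set $W\coloneqq(I-T^*T)^{1/2}$. Then $\|y\|^2=\sum_{n\geq0}\|WT^ny\|^2$ for every vector $y$. We embed the closed span of the vectors $WT^nx$ isometrically in $\ell^2$ and define a symbol by $\overline{\varphi}(\zeta)\coloneqq\sum_{n\geq0}\overline{\zeta}^{\,n}WT^nx$. If $f$ is analytic in a neighborhood of the closed disc, then
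	\[\mathbf{H}_\varphi f=\sum_{n=0}^\infty\overline{\zeta}^{\,n}\,WT^nf(T)x, \qquad\text{so that}\qquad \|\mathbf{H}_\varphi f\|_2=\|f(T)x\|.\]
	Thus \eqref{eq:weiss} follows from \eqref{eq:main}. For a general contraction $T$, we apply this to $rT$, note that $\|k_z(rT)x\|\leq\|k_{rz}(T)x\|$, and let $r\to1^-$. For the sharpness, take $T=S$ and $x=\overline{\varphi}$ with $\varphi$ a polynomial. Then $f(T)x=\mathbf{H}_\varphi f$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:equality} gives a necessary condition for equality in \eqref{eq:main} and one way of producing examples, but it does not describe all of them. Our construction also gives no control of $\|\varphi\|_\infty$.

\begin{problem}
	Describe the symbols $\varphi$ for which $\|\mathbf{H}_\varphi\|=\sqrt{1+e^2}\,K(\varphi)$. Is there a nonzero one in $H^\infty$?
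\end{problem}

Let $C_n$ be the maximum of $\|\mathbf{H}_\varphi\|/K(\varphi)$ over the nonzero polynomials of degree at most $n$. By Theorems~\ref{thm:main} and~\ref{thm:equality}, we have $C_n<\sqrt{1+e^2}$ and $C_n\to\sqrt{1+e^2}$. Each use of Lemma~\ref{lem:glue} multiplies the degree by a large factor, which suggests that the convergence is slow.

\begin{problem}
	Determine the order of decay of $\sqrt{1+e^2}-C_n$.
\end{problem}

We end by returning to the upper estimate in \eqref{eq:basic}. For a bounded positive function $w$ on $\mathbb{T}$ and $0<\delta<1$, let $L_w^+(\delta)$ be the set on which $w\geq\delta\|w\|_\infty$. In \cite{BS24}, the function $w$ is called an \emph{apical Helson--Szeg\H{o} weight} if $w=\exp(u+v)$ for real functions $u$ in $L^\infty$ and $v$ in $L^1$ such that the essential supremum of $|\tilde{v}|$ over some $L_w^+(\delta)$ is less than $\pi/2$. This property enters the sufficient condition for $\|\mathbf{H}_\varphi\|<\|\varphi\|_\infty$ given there. Problem~2 of \cite{BS24} asks whether it passes to all positive powers of $w$, and whether $\pi/2$ can be replaced by $\infty$ in the definition. The answer to both questions is yes, by an argument that is independent of the rest of this paper.

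\begin{claim}
	Suppose that $w=\exp(u+v)$ is bounded, where $u$ is in $L^\infty$ and $v$ is in $L^1$, and that $\tilde{v}$ is essentially bounded on $L_w^+(\delta)$. Then $w^\kappa$ is an apical Helson--Szeg\H{o} weight for every $\kappa>0$.
\end{claim}
\begin{proof}[Proof of Claim]
	The function $v=\log w-u$ is bounded above on $\mathbb{T}$ by some constant $M$, and it is bounded on $L_w^+(\delta)$. Let $G$ be the Herglotz integral of $M-v$. Then $\re G\geq0$, the number $G(0)$ is real, and the boundary function $G=M-v-i\tilde{v}$ is essentially bounded on $L_w^+(\delta)$. For $\varepsilon>0$, set
	\[G_\varepsilon\coloneqq\frac{G}{1+\varepsilon G}.\]
	Since $|1+\varepsilon G|\geq\max(1,\varepsilon|G|)$, we have $|G_\varepsilon|\leq1/\varepsilon$ and $|G_\varepsilon-G|\leq\varepsilon|G|^2$. Now put
	\[u_\varepsilon\coloneqq u+M-\re G_\varepsilon \qquad\text{and}\qquad v_\varepsilon\coloneqq v-M+\re G_\varepsilon.\]
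	Then $w^\kappa=\exp(\kappa u_\varepsilon+\kappa v_\varepsilon)$, where $u_\varepsilon$ is in $L^\infty$ and $v_\varepsilon$ is in $L^1$. Moreover, $\tilde{v}_\varepsilon=\im(G_\varepsilon-G)$, so $|\kappa\tilde{v}_\varepsilon|\leq\kappa\varepsilon|G|^2$. If $\varepsilon$ is small enough, then this is at most $1$ almost everywhere on $L_w^+(\delta)=L_{w^\kappa}^+(\delta^\kappa)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAK68}
V.~M. Adamjan, D.~Z. Arov, and M.~G. Kre\u{\i}n, \emph{Infinite Hankel matrices and generalized problems of Carath\'eodory--Fej\'er and F.~Riesz}, Funkcional. Anal. i Prilo\v{z}en. \textbf{2} (1968), no.~1, 1--19.

\bibitem{Aleksandrov82}
A.~B. Aleksandrov, \emph{The existence of inner functions in a ball}, Mat. Sb. (N.S.) \textbf{118(160)} (1982), 147--163.

\bibitem{BR86}
B.~Berndtsson and T.~J. Ransford, \emph{Analytic multifunctions, the $\overline{\partial}$-equation, and a proof of the corona theorem}, Pacific J. Math. \textbf{124} (1986), 57--72.

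\bibitem{Bonsall84}
F.~F. Bonsall, \emph{Boundedness of Hankel matrices}, J. London Math. Soc. (2) \textbf{29} (1984), 289--300.

\bibitem{Bourgain83}
J.~Bourgain, \emph{Embedding $L^1$ in $L^1/H^1$}, Trans. Amer. Math. Soc. \textbf{278} (1983), 689--702.

\bibitem{Brevig22}
O.~F. Brevig, \emph{Minimal norm Hankel operators}, Proc. Amer. Math. Soc. \textbf{150} (2022), 4383--4391.

\bibitem{BS24}
O.~F. Brevig and K.~Seip, \emph{Maximal norm Hankel operators}, J. Math. Anal. Appl. \textbf{529} (2024), Paper No.~127221; arXiv:2301.07937.

\bibitem{CRW76}
R.~R. Coifman, R.~Rochberg, and G.~Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. (2) \textbf{103} (1976), 611--635.

\bibitem{Dyakonov26}
K.~M. Dyakonov, \emph{The strong reproducing kernel thesis for Hankel operators and the Garsia norm}, arXiv:2609.33242.

\bibitem{FS72}
C.~Fefferman and E.~M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.

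\bibitem{Garnett07}
J.~B. Garnett, \emph{Bounded analytic functions}, revised first ed., Springer, New York, 2007.

\bibitem{Harper06}
Z.~Harper, \emph{Applications of the discrete Weiss conjecture in operator theory}, Integral Equations Operator Theory \textbf{54} (2006), 69--88.

\bibitem{JP01}
B.~Jacob and J.~R. Partington, \emph{The Weiss conjecture on admissibility of observation operators for contraction semigroups}, Integral Equations Operator Theory \textbf{40} (2001), 231--243.

\bibitem{JPP10}
B.~Jacob, J.~R. Partington, and S.~Pott, \emph{Weighted interpolation in Paley--Wiener spaces and finite-time controllability}, J. Funct. Anal. \textbf{259} (2010), 2424--2436.

\bibitem{Nehari57}
Z.~Nehari, \emph{On bounded bilinear forms}, Ann. of Math. (2) \textbf{65} (1957), 153--162.

\bibitem{Osekowski21}
A.~Os\k{e}kowski, \emph{On the best constant in the estimate related to $H^1$--BMO duality}, Proc. Amer. Math. Soc. \textbf{149} (2021), 333--343.

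\bibitem{PTW07}
S.~Petermichl, S.~Treil, and B.~D. Wick, \emph{Carleson potentials and the reproducing kernel thesis for embedding theorems}, Illinois J. Math. \textbf{51} (2007), 1249--1263.

\bibitem{Rudin80}
W.~Rudin, \emph{Function theory in the unit ball of $\mathbb{C}^n$}, Springer, New York, 1980.

\bibitem{SV08}
L.~Slavin and A.~Volberg, \emph{Bellman function and the $H^1$--BMO duality}, arXiv:0809.0322.

\bibitem{Treil15}
S.~Treil, \emph{A remark on the reproducing kernel thesis for Hankel operators}, St. Petersburg Math. J. \textbf{26} (2015), 479--485; arXiv:1201.0063.

\end{thebibliography}
\end{document}
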